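\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\good}{\mathrm{good}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On unirationality of quartic hypersurfaces and sextic double solids in characteristic two}
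\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $2$.
We prove that every smooth quartic hypersurface of dimension at least three over $k$ is unirational.
We also prove that a general sextic double solid and a general double Veronese cone over $k$ are unirational.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field. A variety over $k$ is \emph{unirational} if it is dominated, over $k$, by a projective space.
Most smooth complex Fano threefolds of Picard number one are unirational by classical constructions
(cf.\ \cite[Chapter 10]{IP}). These constructions leave out three families:
\begin{itemize}
\item \emph{quartic threefolds} in $\bP^4$;
\item \emph{sextic double solids}, that is, hypersurfaces of degree $6$ in $\bP(1,1,1,1,3)$;
\item \emph{double Veronese cones}, that is, hypersurfaces of degree $6$ in $\bP(1,1,1,2,3)$.
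\end{itemize}
The following old problem makes sense in every characteristic.

\begin{question}
\label{que1}
Over an algebraically closed field, is a general member of each of these families unirational?
Is every smooth quartic threefold unirational?
\end{question}

The purpose of this paper is to answer both parts of Question \ref{que1} affirmatively in characteristic $2$.
For quartics we can allow any dimension $\ge 3$ and any perfect ground field.
To a quartic hypersurface $X$ we attach an explicit open subset $X^{\good}$ (Definition \ref{good}).
If $X$ is a threefold, it consists of the smooth points which lie on no line of $X$
and at which the second fundamental form defines a smooth conic.

\begin{theorem}
\label{Main1}
Let $k$ be a perfect field of characteristic $2$ and $X\subset \bP^{n+1}_k$ a smooth quartic hypersurface of dimension $n\ge 3$.
Then $X^{\good}$ is dense in $X$. If $X^{\good}$ has a $k$-point, then $X$ is unirational over $k$.
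\end{theorem}

\begin{corollary}
\label{Cor1}
Over an algebraically closed field of characteristic $2$,
every smooth quartic hypersurface of dimension at least $3$ is unirational.
\end{corollary}

\noindent
Let us compare this with earlier results.
Segre \cite{Se} found a smooth unirational quartic threefold, which became a counterexample to the L\"uroth problem
through the work of Iskovskikh and Manin \cite{IM}.
Marchisio \cite{Mar} enlarged Segre's example to a family of special quartics.
In characteristic $0$, a general quartic of dimension at least $5$ is unirational by a theorem of Morin (see \cite{CM}),
and every smooth quartic of sufficiently large dimension is unirational by \cite{HMP}.
In positive characteristic, inseparable parametrizations of special hypersurfaces go back to Zariski and Shioda (see \cite{Sh}).
To our knowledge, there was no characteristic in which a general quartic threefold, or a general quartic fourfold,
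was known to be unirational.

Our proof of Theorem \ref{Main1} uses Segre's construction:
a line with contact of order three at a point $x$ meets the quartic in one further point.
These lines are parametrized by a quadric, and the classical difficulty is that this quadric
need not have a point over the field of definition of $x$.
In characteristic $2$ it does have one over the perfect closure of that field.
This well-known property of quadrics allows us to repeat the construction as often as we like.
The further points sweep out a variety whose tangent space at $x$ is all of $T_xX$,
and so the repetition cannot stop at a proper subvariety.
To reach \emph{every} smooth quartic, we also show that the second fundamental form
of a smooth quartic threefold in characteristic $2$ cannot be degenerate everywhere (Proposition \ref{nondeg}).

The other two families consist of double covers. In characteristic $2$ they are branched along a surface of degree $3$
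rather than $6$, and this surface is in general rational. From this we obtain our second theorem.

\begin{theorem}
\label{Main2}
Over an algebraically closed field of characteristic $2$,
a general sextic double solid and a general double Veronese cone are unirational.
\end{theorem}

\noindent
Here ``general'' refers to a dense Zariski open subset of the space of equations.
For recent work on these two families in characteristic $0$, we refer to Massarenti \cite{Mas},
who derives a unirationality criterion for double Veronese cones from a construction of
Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP},
and to Cheltsov and Tschinkel \cite{CT}, who study the weaker property of potential density on sextic double solids.

All our constructions take square roots of parameters.
Hence they say nothing about separable unirationality, and nothing about other characteristics.
Moreover, we do not treat all smooth members of the families in Theorem \ref{Main2}. The following is left open.

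\begin{question}
In characteristic $2$, is every smooth sextic double solid unirational?
Is a general quartic threefold separably unirational?
\end{question}

The paper is arranged as follows.
Section 2 collects the facts on perfect closures and quadrics that we need.
In Section 3, we define good points and show that every smooth quartic has them.
In Section 4, we prove Theorem \ref{Main1} and give arithmetic consequences.
Section 5 is devoted to Theorem \ref{Main2}.

\vspace{3mm}
\noindent
{\bf Notation and convention:}
From now on, \emph{all fields have characteristic $2$}.
A variety is an integral separated scheme of finite type over a field.
The perfect closure of a field $F$ is denoted by $F^{\perf}$.
For a vector space or a vector bundle $V$, we write $\bP(V)$ for the space of lines in $V$.
The Zariski tangent space of $X$ at $x$ is denoted by $T_xX$.

\section{Preliminaries}

The facts in this section are elementary and known. We include the short proofs.

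\subsection{Perfect closures}

A variety $Z$ over $k$ is unirational if and only if $k(Z)$ embeds, over $k$, into $k(t_1,\dots,t_m)$ for some $m\ge 0$.

\begin{lemma}
\label{perf}
Let $k$ be a perfect field, $Z$ a unirational variety over $k$ and $F=k(Z)^{\perf}$.
Let $Y$ be a variety over $k$ such that $k(Y)$ embeds, over $k$, into a purely transcendental extension $F(s_1,\dots,s_r)$ of $F$.
Then $Y$ is unirational.
\end{lemma}

\begin{proof}
Embed $k(Z)$ into $k(t_1,\dots,t_m)$. Since $k$ is perfect, $F(s_1,\dots,s_r)$ embeds into the increasing union of the fields
\[
k(t_1^{1/2^a},\dots,t_m^{1/2^a},s_1,\dots,s_r),\qquad a\ge 0.
\]
Each of them is purely transcendental over $k$, and one of them contains the finitely generated field $k(Y)$.
\end{proof}

\subsection{Quadrics}

The \emph{polar form} of a quadratic form $q$ is the alternating bilinear form $b(u,v)=q(u+v)+q(u)+q(v)$.
The singular points of the quadric $q=0$ are the zeros of $q$ in the kernel of $b$.
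For a ternary form $q=\sum_i a_iv_i^2+\sum_{i<j}b_{ij}v_iv_j$, we put
\begin{equation}
\label{disc}
\Delta(q)=a_1b_{23}^2+a_2b_{13}^2+a_3b_{12}^2+b_{12}b_{13}b_{23}.
\end{equation}

\begin{lemma}
\label{ternary}
Let $q$ be a ternary quadratic form over an algebraically closed field.
Then $q$ defines a smooth conic if and only if $\Delta(q)\ne 0$.
If $\Delta(q)=0$ and the polar form of $q$ is not zero, then $q=v_1v_2$ in suitable coordinates.
\end{lemma}

\begin{proof}
If $b=0$, then $q$ is a square and $\Delta(q)=0$.
Otherwise the kernel of $b$ is spanned by $\nu=(b_{23},b_{13},b_{12})$, and $q(\nu)=\Delta(q)$.
If $q(\nu)=0$, then $q$ descends to a binary form with non-degenerate polar form,
which is a product of two independent linear forms.
\end{proof}

\begin{lemma}
\label{quadric}
Over a perfect field $F$, every geometrically integral quadric hypersurface of positive dimension is rational.
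\end{lemma}

\begin{proof}
Let $q$ be an equation. On the kernel of the polar form, $q$ is the square of a linear form defined over $F$, because $F$ is perfect.
Thus the singular locus is a linear space defined over $F$, and the quadric is a cone over a smooth quadric.
We may therefore assume that it is smooth. It still involves at least three variables, since binary forms factor over $\overline{F}$.

Take a vector $u\ne 0$. Its orthogonal space has dimension at least $2$, so it contains a vector $v$ independent of $u$. Then
\[
q(\alpha u+\beta v)=\bigl(\alpha\sqrt{q(u)}+\beta\sqrt{q(v)}\bigr)^2
\]
has a non-trivial zero over $F$. Projection from this point is a birational map to a projective space.
\end{proof}

\subsection{Second fundamental forms}
\label{second}

Let $X$ be a hypersurface in a projective or affine space, $F$ an extension of the ground field and $x\in X(F)$ a smooth point.
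The restriction of an equation of $X$ to the tangent hyperplane at $x$ vanishes to order at least $2$ at $x$.
Its quadratic part $q_x$ is a quadratic form on $T_xX$, well-defined up to a non-zero scalar.
We call it the \emph{second fundamental form}, and we denote its zero scheme by $\Gamma_x\subset \bP(T_xX)$.

We need a local formula for it. Let $x$ be a smooth $k$-point and choose affine coordinates $(y,z)=(y_1,\dots,y_n,z)$
centered at $x$ in which the tangent hyperplane is $z=0$. An equation $G$ of $X$ factors in $k[\![y,z]\!]$ as
\begin{equation}
\label{graph}
G(y,z)=(\text{unit})\cdot (z-g(y)),\qquad g\in (y_1,\dots,y_n)^2k[\![y]\!].
\end{equation}
Let $\partial_i=\partial/\partial y_i$, and let $D_i$ be the second Hasse derivative in $y_i$, so that $D_i(y_i^m)=\binom{m}{2}y_i^{m-2}$.
Substitute $(y+v,\ g(y)+\sum_i v_i\partial_ig(y))$ for $(y,z)$ in (\ref{graph}) and expand in $v$.
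We find that the second fundamental form at the point $(y,g(y))$, which has coordinates in the fraction field of $k[\![y]\!]$, is
\begin{equation}
\label{formal}
\sum_i (D_ig)\,v_i^2+\sum_{i<j}(\partial_i\partial_jg)\,v_iv_j.
\end{equation}
Putting $y=0$ we recover $q_x$, which is the quadratic part of $g$.
The Gauss map, which sends a point to its tangent hyperplane, has the local coordinates
$(\partial_1g,\dots,\partial_ng,\ g-\sum_i y_i\partial_ig)$.
Hence its differential vanishes at $x$ if and only if the polar form of $q_x$ is zero.

\section{Good points on quartics}

\subsection{Definitions}

Let $X\subset \bP^{n+1}_k$ be a quartic hypersurface with equation $f$, and suppose $n\ge 3$.
Let $x\in X(F)$ be a smooth point.
Choose coordinates $(y_0:y_1:\dots:y_n:z)$ over $F$ such that $x=(1:0:\dots:0)$ and the tangent hyperplane at $x$ is $z=0$. Then
\begin{equation}
\label{expansion}
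f(1,y,0)=f_2(y)+f_3(y)+f_4(y)
\end{equation}
with forms $f_i$ of degree $i$ in $y=(y_1,\dots,y_n)$. We have $f_2=q_x$.
The common zeros of $f_2,f_3,f_4$ in $\bP(T_xX)=\bP^{n-1}$ are the directions of the lines of $X$ through $x$.

\begin{definition}
\label{good}
The point $x$ is \emph{good} if, over $\overline{F}$, there is a plane $\Pi\subset \bP(T_xX)$ such that
\begin{enumerate}
\item[(1)] $\Gamma_x\cap \Pi$ is a smooth conic, and
\item[(2)] no point of $\Pi$ is the direction of a line contained in $X$.
\end{enumerate}
\end{definition}

The pairs $(x,\Pi)$ form a Grassmann bundle over the smooth locus of $X$.
On it, (1) is an open condition by Lemma \ref{ternary}, and (2) is an open condition since $\Pi$ is proper.
The bundle projection is an open map. Hence the good points are exactly the points of an open subscheme $X^{\good}\subset X$.
The same argument applies to families of quartics, and the formation of $X^{\good}$ commutes with base change.

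The goal of this section is the following.

\begin{theorem}
\label{exist}
If $X$ is smooth, then $X^{\good}$ is not empty.
\end{theorem}

In the next two subsections, $k$ is algebraically closed and $X\subset \bP^4_k$ is a smooth quartic threefold with equation $f$.

\subsection{Lines on quartic threefolds}

Families of lines on smooth quartic threefolds, including the case of positive characteristic, were studied by Collino \cite{Co}.
We claim no novelty for the next statement, but we prove it in characteristic $2$ for the reader's convenience.
Note that it fails for the Fermat quartic in characteristic $3$.

\begin{proposition}
\label{lines}
The lines contained in $X$ do not cover $X$.
\end{proposition}

\begin{proof}
Assume that they do. Then the Fano scheme of lines of $X$ contains an integral projective surface.
Let $Y$ be a resolution of this surface and
$0\to \cS\to \cO_Y^{5}\to \cQ\to 0$ the tautological sequence, where $\cS$ has rank $2$.
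Let $\pi\colon P=\bP(\cS)\to Y$ be the family of lines and $\xi$ the pull-back to $P$ of the hyperplane class of $X$.
We put $h=c_1(\cS^{\vee})$ and $c=c_2(\cS)$, and compute in Chow rings with rational coefficients.
Then $\xi$ is nef, $\deg h^2>0$, and
\begin{equation}
\label{chern}
\xi^2=h\xi-c,\qquad c_1(\cQ)=h,\qquad c_2(\cQ)=h^2-c.
\end{equation}

Since $X$ is smooth, the partial derivatives of $f$ define a surjection $\cO_P^5\to \cO_P(3\xi)$.
It kills $\pi^*\cS$, because $f$ vanishes on each line of the family.
We thus obtain a map $\phi\colon \cQ\to \pi_*\cO_P(3\xi)$.

We claim that $\phi$ has rank $2$ everywhere.
At a line $\ell$ it is given by three binary cubics without a common zero, so the rank is at least $2$.
Let $\mathcal{K}$ be the kernel of the resulting surjection $\cO_{\ell}^3\to \cO_{\ell}(3)$.
The normal bundle of $\ell$ in $X$ is $\mathcal{K}(1)$.
If the rank were $3$, then $\mathcal{K}$ would have no sections, so $\mathcal{K}\simeq \cO(-1)\oplus\cO(-2)$.
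The tangent space $H^0(\ell,\mathcal{K}(1))$ of the Fano scheme at $\ell$ would have dimension $1$,
which is impossible as $\ell$ lies on a surface in that scheme. This proves the claim.

Thus the image $\cM$ of $\phi$ is a bundle of rank $2$, and the kernel $\cL$ is a line bundle.
The surjection $\pi^*\cM\to \cO_P(3\xi)$ gives $9\xi^2-3c_1(\cM)\xi+c_2(\cM)=0$.
Comparing this with (\ref{chern}), we get $c_1(\cM)=3h$ and $c_2(\cM)=9c$, and hence $c_1(\cL)=-2h$.
The equality $c_2(\cQ)=c_1(\cL)c_1(\cM)+c_2(\cM)$ now reads $h^2-c=-6h^2+9c$, that is,
\[
10c=7h^2.
\]

The same surjection defines a $Y$-morphism $P\to \bP(\cM^{\vee})$ of degree $3$ on each fiber.
It is separable, because $3$ is odd. So its ramification divisor $R$ is effective.
The relative tangent bundles of the source and the target have classes $2\xi-h$ and $6\xi-3h$ on $P$, so $R=4\xi-2h$.
By (\ref{chern}), we have $\deg \xi^3=\deg(h^2-c)$ and $\deg h\xi^2=\deg h^2$. Therefore
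\[
\deg (R\cdot \xi^2)=\deg(2h^2-4c)=-\tfrac45\deg h^2<0.
\]
This contradicts the fact that $\xi$ is nef.
\end{proof}

\subsection{Non-degeneracy of the second fundamental form}

Let $\Sigma\subset \bP^4$ be the set of common zeros of the five partial derivatives of $f$.
It is closed and disjoint from the hypersurface $X$, and hence finite.

\begin{lemma}
\label{strange}
No point of $\Sigma$ lies on all tangent hyperplanes of $X$.
\end{lemma}

\begin{proof}
Assume that $o\in \Sigma$ does. Choose coordinates $(x_0:\dots:x_4)$ with $o=(1:0:0:0:0)$.
The cubic $\partial f/\partial x_0$ vanishes on $X$, and so it is zero.
Euler's formula then gives $\sum_{i=1}^4x_i\,\partial f/\partial x_i=4f=0$.
Since $o\notin X$, projection from $o$ is a finite morphism $\rho\colon X\to \bP^3$ of degree $4$.
By the Euler sequence, $(\partial f/\partial x_i)_{1\le i\le 4}$ is a section of $\rho^*(\Omega^1_{\bP^3}(4))$.
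It has no zero, because $X$ is smooth. So the third Chern class of this bundle vanishes.
But $c_3(\Omega^1_{\bP^3}(4))$ is the coefficient of $t^3$ in $(1+3t)^4/(1+4t)$, which is $20$.
This is a contradiction.
\end{proof}

\begin{lemma}
\label{polar}
For a general point $x\in X$, the polar form of $q_x$ is not zero.
\end{lemma}

\begin{proof}
Every hypersurface of degree $d\le 2N-3$ in $\bP^N$ over an algebraically closed field contains a line (\cite[Theorem V.4.3]{Ko}).
Take a line $\ell\subset X$.
The Gauss map of $X$ is a morphism which pulls $\cO(1)$ back to $\cO_X(3)$.
This bundle has odd degree on $\ell$, so the restriction of the Gauss map to $\ell$ does not factor through Frobenius.
Hence the differential of the Gauss map is not identically zero, and we conclude by Subsection \ref{second}.
\end{proof}

\begin{proposition}
\label{nondeg}
For a general point $x\in X$, the conic $\Gamma_x$ is smooth.
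\end{proposition}

\begin{proof}
The condition is open. Assume that it fails at every point of $X$, including the generic point.
Let $x\in X(k)$ be any point at which the polar form of $q_x$ is not zero.
We show that the tangent hyperplane at $x$ meets $\Sigma$.

Choose coordinates as in (\ref{expansion}), and let $g=g_2+g_3+g_4+\cdots$ be the series of (\ref{graph}),
decomposed into homogeneous parts. By Lemma \ref{ternary}, we may assume $g_2=y_1y_2$.
In $k[\![y_1,y_2,y_3]\!]$ we put
\[
\mfm=(y_1,y_2,y_3),\qquad I=(y_1,y_2),\qquad a_i=D_ig,\qquad b_{ij}=\partial_i\partial_jg.
\]
By our assumption, the invariant (\ref{disc}) of the form (\ref{formal}) is zero.
Since $b_{12}$ is a unit, this implies
\begin{equation}
\label{key}
D_3g=a_3\in (b_{13},b_{23})^2.
\end{equation}

We use (\ref{key}) twice. First, $b_{13},b_{23}\in \mfm$, so $D_3g_3=0$.
As $D_3(y_3^3)=y_3$ and $D_3(y_iy_3^2)=y_i$ for $i=1,2$, we get $g_3\in I^2$.
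It follows that $b_{13},b_{23}\in I+\mfm^2$.
Applying (\ref{key}) again, we get $D_3g\in I^2+\mfm^3$, and so $D_3g_4\in I^2$.
As $D_3(y_iy_3^3)=y_iy_3$ for $i=1,2$, the monomials $y_1y_3^3$ and $y_2y_3^3$ do not occur in $g_4$.
The monomial ideal $I^2+(y_3^4)$ contains $\mfm^5$, and thus it contains $g$.
By (\ref{graph}), it also contains the polynomial $f(1,y,0)$, whose degree is at most $4$. Hence
\[
f=z\,f'+\beta y_3^4+f'',
\]
where $f'$ is a cubic form, $\beta\in k$, and $f''$ is a quartic form in the ideal $(y_1,y_2)^2$.
Consequently the derivatives $\partial f/\partial y_i$ for $0\le i\le 3$ vanish identically on the line $y_1=y_2=z=0$.
The remaining derivative $\partial f/\partial z$ has a zero on this line.
This zero is a point of $\Sigma$ on the tangent hyperplane $z=0$, as desired.

By Lemma \ref{polar}, the above applies to all $x$ in a dense open subset of $X$.
Since $\Sigma$ is finite and $X$ is irreducible, a single point of $\Sigma$ lies on all tangent hyperplanes.
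This contradicts Lemma \ref{strange}.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}

We may assume that $k$ is algebraically closed.
If $n=3$, then the union of the lines of $X$ is a proper closed subset by Proposition \ref{lines}.
Together with Proposition \ref{nondeg}, this shows that a general point is good.
If $n>3$, then Bertini's theorem gives a smooth linear section $X'=X\cap \bP^4$ of dimension $3$.
A good point $x$ of $X'$ is a good point of $X$, as we see by taking $\Pi=\bP(T_xX')$. \qed

\section{Unirationality of quartics}

In this section $k$ is a perfect field and $X\subset \bP^{n+1}_k$ is an integral quartic hypersurface of dimension $n\ge 3$.
We do not assume that $X$ is smooth unless we say so.

\subsection{The residual variety of a good point}

Let $F$ be a perfect extension of $k$ and $x\in X^{\good}(F)$.
With the notation of (\ref{expansion}), we define a closed subscheme $W_x$ of the affine space $\bA^n_F=\{y_0=1,\ z=0\}$ by
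\[
W_x\colon\quad f_2(y)=0,\qquad f_3(y)+f_4(y)=0.
\]
It is a locally closed subscheme of $X_F$ which contains $x$.

\begin{proposition}
\label{residual}
$(1)$ The scheme $W_x$ is integral and is rational over $F$.

\noindent
$(2)$ We have $T_xW_x=T_xX_F$.
\end{proposition}

\begin{proof}
(1) Let $\Pi$ be as in Definition \ref{good}.
The form $f_2$ is irreducible over $\overline{F}$, since its restriction to $\Pi$ is.
So $\Gamma_x$ is geometrically integral, and it is rational over $F$ by Lemma \ref{quadric}.
Each of $f_3$ and $f_4$ has a zero on the conic $\Gamma_x\cap\Pi$, and they have no common zero there.
Hence neither of them is divisible by $f_2$.
In particular, $W_x$ is a complete intersection of pure dimension $n-2$.

Let $W_x^{\circ}\subset W_x$ be the open subscheme where $f_4\ne 0$.
Its complement is the cone $f_2=f_3=f_4=0$. This cone has dimension at most $n-3$,
because its projectivization misses a plane. Thus $W_x^{\circ}$ is dense in $W_x$.
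The map $y\mapsto [y]$ is an isomorphism of schemes from $W_x^{\circ}$ onto the open subscheme $f_3f_4\ne 0$ of $\Gamma_x$;
its inverse is
\[
[v]\longmapsto \frac{f_3(v)}{f_4(v)}\,v.
\]
Therefore $W_x$ is irreducible and generically reduced.
A complete intersection has no embedded components, so $W_x$ is integral. It is birational to $\Gamma_x$.

\noindent
(2) The two equations of $W_x$ have no linear terms.
\end{proof}

\subsection{A criterion for unirationality}

\begin{theorem}
\label{criterion}
If $X^{\good}(k)\ne\emptyset$, then $X$ is unirational over $k$.
\end{theorem}

\begin{proof}
Put $U=X^{\good}$. A $k$-point of $U$ is a unirational closed subvariety of $U$.
Among all closed subvarieties of $U$ which are unirational over $k$, choose one of the largest dimension and call it $Z$.
We have to show that $\dim Z=n$.

Put $F=k(Z)^{\perf}$, and let $x\in Z(F)$ be the point given by the inclusion $k(Z)\subset F$. It is a good point.
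By Proposition \ref{residual} (1), $W=W_x\cap U_F$ is a rational variety over $F$ containing $x$.
Let $Z'\subset U$ be the closure of the image of $W\to U_F\to U$, with its reduced structure.
Since $W$ is integral, $Z'$ is a variety and $W\to U$ factors through a dominant morphism $W\to Z'$.
This has two consequences. First, $W$ is a subscheme of $Z'_F$.
Second, $k(Z')$ embeds into $F(W)$, and so $Z'$ is unirational by Lemma \ref{perf}.

The image of $x$ in $U$ is the generic point of $Z$. Hence $Z\subset Z'$, and $Z=Z'$ by the choice of $Z$.
Thus $W$ is a subscheme of $Z_F$, and Proposition \ref{residual} (2) gives
\[
n=\dim_F T_xW\le \dim_F T_xZ_F.
\]
As $k$ is perfect, $Z$ is smooth over $k$ at its generic point, so $Z_F$ is smooth over $F$ at $x$.
The right-hand side is therefore $\dim Z$.
\end{proof}

\subsection{Proof of Theorem \ref{Main1}}

Let $X$ be smooth. Then it is geometrically integral, and $X^{\good}$ is dense by Theorem \ref{exist}.
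The second assertion is Theorem \ref{criterion}.
If $k$ is algebraically closed, then $X^{\good}$ has a $k$-point, and Corollary \ref{Cor1} follows. \qed

\subsection{Some consequences}

Harris and Tschinkel \cite{HT} proved that rational points on a smooth quartic of dimension at least $3$
over a number field become dense after a finite extension.
The assertion (2) below is the corresponding statement in characteristic $2$. It applies in particular to global function fields.

\begin{corollary}
Let $X$ be a smooth quartic hypersurface of dimension at least $3$ over an infinite field $K$ of characteristic $2$.

\noindent
$(1)$ If $K$ is perfect, then $X$ is unirational over $K$ if and only if $X(K)$ is Zariski dense.

\noindent
$(2)$ There is a finite extension $K'/K$ such that $X(K')$ is Zariski dense in $X_{K'}$.
\end{corollary}

\begin{proof}
A unirational variety over an infinite field has a dense set of rational points.
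Conversely, a dense set of points meets $X^{\good}$. So (1) follows from Theorem \ref{Main1}.
For (2), note that a parametrization over $\overline{K}$, which exists by Corollary \ref{Cor1}, is defined over a finite extension of $K$.
\end{proof}

\begin{corollary}
For each $n\ge 3$ there is a constant $q_0$ with the following property.
If $q\ge q_0$ is a power of $2$, then every smooth quartic hypersurface of dimension $n$ over $\bF_q$ is unirational over $\bF_q$.
\end{corollary}

\begin{proof}
The good points form an open subscheme of the universal smooth quartic over $\bF_2$.
By Theorem \ref{exist}, its fibers over the parameter space are non-empty and geometrically integral.
By the Lang--Weil estimate in families (\cite{LW}, \cite[Theorem 7.7.1]{Po}),
the fiber over any $\bF_q$-point has $q^n+O(q^{n-1/2})$ rational points, with a constant depending only on $n$.
Hence Theorem \ref{Main1} applies once $q$ is large.
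\end{proof}

\section{Sextic double solids and double Veronese cones}

In this section $k$ is algebraically closed. We treat the two families at the same time.
Fix $e\in\{1,2\}$, give the variables $y=(y_1,y_2,y_3)$ the weights $(1,1,e)$,
and let $V_d\subset k[y]$ be the space of polynomials of weighted degree at most $d$.
Elements of $V_d$ also have ordinary degree at most $d$.
A general hypersurface of degree $6$ in $\bP(1,1,1,e,3)$ has a dense affine chart
\[
X_{A,B}\subset \bA^4\colon\quad G(y,w):=w^2+A(y)\,w+B(y)=0,\qquad (A,B)\in V_3\times V_6.
\]
The case $e=1$ gives sextic double solids and the case $e=2$ gives double Veronese cones.
The double cover $X_{A,B}\to \bA^3$ is branched along the surface $S_A=\{A=0\}$.

\subsection{Osculating cubics}

We consider curves $t\mapsto (s+tv,\,c(t))$ in $\bA^4$, where $s,v\in \bA^3$ and $c(t)=c_0+c_1t+c_2t^2+c_3t^3$. Write
\[
G(s+tv,\,c(t))=E_0+E_1t+\dots+E_6t^6.
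\]
If such a curve has contact of order five with $X_{A,B}$ at $t=0$, then it meets $X_{A,B}$ in at most one further point.
We apply this at points of the ramification surface. It then amounts to the method of Fermat and Euler
for deriving one point of a genus one double cover of the line from another.
Curves of genus one on Fano threefolds were used for potential density in \cite{BT} and \cite{HT}.

\begin{definition}
\label{osc}
Let $\cV\subset \bA^{10}\times V_3\times V_6$ be the locally closed subscheme of tuples $(s,v,c,A,B)$ defined by the seven equations
\[
A(s)=0,\qquad E_0=E_1=E_2=E_3=E_4=0,\qquad E_5+E_6=0
\]
and the following open conditions:
\begin{enumerate}
\item[(1)] the derivative of $A$ at $s$ in the direction $v$ is not zero;
\item[(2)] $E_6\ne 0$;
\item[(3)] $P=(s,c_0)$ is a smooth point of $X_{A,B}$, and $\Gamma_P$ is a smooth conic.
\end{enumerate}
We denote by $\cV_{A,B}$ the fiber of $\cV$ over $(A,B)$.
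\end{definition}

The equations imply $G(s+v,c(1))=0$. So we have a morphism
\[
\Phi\colon \cV_{A,B}\to X_{A,B},\qquad (s,v,c)\mapsto (s+v,\,c(1)).
\]

\begin{proposition}
\label{image}
Suppose that $S_A$ is an integral rational surface and that $\cV_{A,B}$ is not empty.
Then $\Phi(\cV_{A,B})$ is contained in a unirational closed subvariety of $X_{A,B}$.
\end{proposition}

\begin{proof}
Let $R$ be the preimage of $S_A$ in $X_{A,B}$, with its reduced structure. On it we have $w^2=B$.
Hence $R$ is integral and $k(R)\subset k(S_A)^{\perf}$, so $R$ is unirational by Lemma \ref{perf}.
Let $R^{\circ}\subset R$ be the non-empty open subset where Definition \ref{osc} (3) holds.
The conics $\Gamma_P$ form a smooth conic bundle $\cC\to R^{\circ}$.
Its generic fiber becomes rational over $k(R)^{\perf}$ by Lemma \ref{quadric}.
Thus $\cC$ is a unirational variety, again by Lemma \ref{perf}.

For $P=(s,c_0)\in R^{\circ}$, let $A_i$ and $H_i$ be the parts of degree $i$ in $v$ of
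$A(s+v)$ and of $c_0A(s+v)+B(s+v)$, respectively. Then $E_0=0$ and
\begin{align*}
E_1&=H_1, & E_4&=c_3A_1+c_2^2+c_2A_2+c_1A_3+H_4,\\
E_2&=c_1^2+c_1A_1+H_2, & E_5&=c_3A_2+c_2A_3+H_5,\\
E_3&=c_2A_1+c_1A_2+H_3, & E_6&=c_3^2+c_3A_3+H_6.
\end{align*}
The equations $E_1=E_2=0$ say exactly that $(v:c_1)\in \Gamma_P$.
If moreover $A_1\ne 0$, the equations $E_3=E_4=0$ determine $c_2$ and then $c_3$ uniquely.
If also $E_6\ne 0$, we put $\tau=E_5/E_6$ and
\[
\Psi(P,(v:c_1))=(s+\tau v,\ c(\tau))\in X_{A,B}.
\]
Multiplying $(v,c_1)$ by $\lambda\ne 0$ multiplies $c_i$ and $E_i$ by $\lambda^i$, and $\tau$ by $\lambda^{-1}$.
So $\Psi$ is a well-defined morphism on an open subset of $\cC$.

Let $(s,v,c)$ be a point of $\cV_{A,B}$. By Definition \ref{osc}, $\Psi$ is defined at $((s,c_0),(v:c_1))$,
we have $\tau=1$ there, and the value of $\Psi$ is $\Phi(s,v,c)$.
Hence the closure of the image of $\Psi$ has the required properties.
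\end{proof}

\subsection{Dominance}

\begin{proposition}
\label{dominant}
For a general pair $(A,B)\in V_3\times V_6$, the image $\Phi(\cV_{A,B})$ contains a non-empty open subset of $X_{A,B}$.
\end{proposition}

\begin{proof}
Put $N=\dim (V_3\times V_6)$, and let $\cX\subset \bA^4\times V_3\times V_6$ be the universal hypersurface.
Solving its equation for the constant term of $B$, we see that $\cX$ is irreducible of dimension $N+3$.
Every irreducible component of $\cV$ has dimension at least $N+10-7=N+3$.
The maps $\Phi$ fit together to a morphism $\Phi\colon \cV\to \cX$.

It is enough to find one point of $\cV$ which is isolated in its fiber under $\Phi$.
Indeed, a component of $\cV$ through such a point has an image of dimension at least $N+3$.
Then $\Phi(\cV)$ contains a dense open subset of $\cX$, and this subset meets $X_{A,B}$ for general $(A,B)$.

Take
\[
A=y_1,\qquad B=y_2+y_3^2+y_1^4y_3+y_1^5+y_1^6,\qquad s=0,\qquad v=(1,0,0),\qquad c=0.
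\]
We have $B\in V_6$ for both values of $e$, and $G(s+tv,c(t))=t^5+t^6$.
The seven equations and the conditions (1) and (2) of Definition \ref{osc} clearly hold.
At the origin the tangent hyperplane is $y_2=0$, and the second fundamental form is $w^2+y_1w+y_3^2$.
Its invariant (\ref{disc}) is $1$, so (3) holds as well. Thus we have a point of $\cV$.

Consider a tangent vector to the fiber of $\Phi$ at this point, that is, a deformation over $k[\varepsilon]/(\varepsilon^2)$
which fixes $A$, $B$, $s+v$ and $c(1)$. Since $A(s)=0$, it has the form
\[
s+tv=\bigl(t,\ \varepsilon\alpha(1+t),\ \varepsilon\beta(1+t)\bigr),\qquad c(t)=\varepsilon(1+t)\,d(t)
\]
with $\alpha,\beta\in k$ and a polynomial $d\in k[t]$ of degree at most $2$. We compute
\[
G(s+tv,c(t))=t^5+t^6+\varepsilon(1+t)\bigl(\alpha+t\,d(t)+\beta t^4\bigr).
\]
The equations $E_0=\dots=E_4=0$ force $t^5$ to divide $\alpha+t\,d(t)+\beta t^4$.
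Hence $\alpha=\beta=0$ and $d=0$. So the tangent space of the fiber is zero, and the point is isolated.
\end{proof}

\subsection{Proof of Theorem \ref{Main2}}

For a general $A\in V_3$, the surface $S_A$ is integral and rational.
Indeed, if $e=1$ it is an open subset of a smooth cubic surface.
If $e=2$, then $A=a(y_1,y_2)\,y_3+a'(y_1,y_2)$ with non-zero coprime polynomials $a$ and $a'$.

The polynomial $G$ is reducible only if $B=C^2+AC$ for some polynomial $C$, which necessarily lies in $V_3$.
Since $\dim V_3<\dim V_6$, the hypersurface $X_{A,B}$ is integral for general $(A,B)$.

Now let $(A,B)$ be general. By Proposition \ref{dominant}, $\Phi(\cV_{A,B})$ is dense in $X_{A,B}$.
By Proposition \ref{image}, it lies in a unirational closed subvariety. This subvariety must be $X_{A,B}$ itself. \qed

\begin{remark}
The argument needs a unirational component of the branch surface.
It does not apply to a sextic double solid for which $S_A$ is a cone over a smooth plane cubic,
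and we do not know whether such threefolds are unirational.
\end{remark}

\end{document}
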